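# Norm-attaining operators of finite rank: approximation holds in rank two and fails in rank three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the problem of whether finite-rank operators can be approximated by norm-attaining operators. Every two-dimensional real Banach space has Lindenstrauss's property B, so the answer is yes in rank two. In rank three it is no: the Euclidean space $\ell_2^3$ fails property B, with a renorming of $c_0$ as domain. Both results follow from criteria on the rank of the Hessian of the norm of the range. We also show that every infinite-dimensional real Banach space admits norm-attaining operators of every finite rank, and that over the complex field approximation already fails in rank two.

## 1. Introduction

Banach spaces are real unless stated otherwise, $B_X$ is the closed unit ball of $X$, and $|\cdot|$ is the Euclidean norm. An operator $T\in\mathcal L(X,Y)$ *attains its norm* if $\|Tx\|=\|T\|$ for some $x\in B_X$. The space $Y$ has *property B* if the norm-attaining operators are dense in $\mathcal L(X,Y)$ for every $X$.

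### Previous results

The Bishop–Phelps theorem [BP] says that the scalar field has property B. Lindenstrauss [L] proved the same for finite-dimensional polyhedral spaces, and Acosta, Aguirre and Payá [AAP] extended this to spaces with property quasi-$\beta$.

In the other direction, Gowers [Go] showed that $\ell_p$ fails property B for $1<p<\infty$. Acosta [A] showed that every infinite-dimensional strictly convex space fails it. Using the failure of the approximation property, Martín [M1] found compact operators that are not limits of norm-attaining operators.

None of these counterexamples has finite rank. Whether every finite-dimensional space has property B is a problem going back to the 1960s. Johnson and Wolfe [JW, Question 6] called the case of the Euclidean plane "the most irritating open problem about norm-attaining operators". It is still recorded as open in [KLMR].

Kadets, López, Martín and Werner [KLMW] obtained positive results for domains whose norm-attaining functionals contain enough subspaces or cones. They asked whether every Banach space of dimension at least two admits even one norm-attaining operator onto $\ell_2^2$. Martín [M2] then constructed a space to which these criteria do not apply.

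Choi, del Río, Fovelle, Jung and Martín [CRFJM] introduced a stronger form of norm attainment. An operator $T$ is *range strongly exposing* (RSE) if there is a unit vector $x_0$ with the following property: whenever $x_n\in B_X$ and $\|Tx_n\|\to\|T\|$, a subsequence of $(Tx_n)$ converges to a unimodular multiple of $Tx_0$. They proved that for every infinite-dimensional range there is a domain for which RSE operators are not dense. They left the finite-dimensional case open, even for the range $\ell_\infty^m$.

### New results

By Alexandrov's theorem, a convex function on an open convex subset of $\mathbb R^n$ has a second-order Taylor expansion at almost every point. Hessians of convex functions are understood in this sense.

**Theorem A.** *Let $Y$ be a finite-dimensional space whose norm has Hessian of rank at most one almost everywhere. Then the RSE operators are dense in $\mathcal L(X,Y)$ for every Banach space $X$. In particular, $Y$ has property B.*

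**Theorem B.** *Let $Y$ be a Banach space whose norm is of class $C^2$ near some point at which its Hessian has rank at least two. Then there are a space $X$ isomorphic to $c_0$ and a rank-three operator $X\to Y$ that is not a limit of norm-attaining operators.*

The Hessian of a norm vanishes in the radial direction. So Theorem A covers all two-dimensional spaces, as well as polyhedral ones. We obtain the following.

**Corollary.**

1. *Every two-dimensional space has property B. Thus every rank-two operator between real Banach spaces is a limit of norm-attaining rank-two operators.*
2. *For $1<p<\infty$, the space $\ell_p^n$ has property B if and only if $n\le2$.*
3. *Suppose that the norm of a finite-dimensional space is $C^2$ on an open set of full measure. Then the space has property B if and only if the Hessian has rank at most one throughout that set.*

Theorem A also applies to most norms on $\mathbb R^n$ in the sense of Baire category (Remark 5.1). We do not classify the norms that satisfy neither hypothesis.

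The next theorem answers the existence questions of [KLMW] and [M2] in every rank.

**Theorem C.** *If $X$ and $Y$ have dimension at least $n$, there is a norm-attaining operator $X\to Y$ of rank exactly $n$.*

The complex case is different, and much easier.

**Theorem D.** *Let $X$ be the complex space $L_1(\mathbb T)/H_0^1$, and let $T\colon X\to Y$ be complex-linear. Suppose that $T$ is RSE, or that $T$ attains its norm and $Y$ is strictly convex. Then $T$ has rank at most one. In particular, complex $\ell_2^2$ fails property B.*

So the question of [CRFJM] about $\ell_\infty^m$, $m\ge2$, has a positive answer over $\mathbb R$ and a negative answer over $\mathbb C$.

The reason for the threshold between two and three dimensions is that a bound on the Laplacian bounds the Hessian in one variable, but not in two. Section 2 turns this failure into a Banach space. Sections 3–5, which are independent of Section 2, prove the positive results by running a Bishop–Phelps argument along a controlled heat flow.

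## 2. Proof of Theorem B

Laplacians in this section are taken in the sense of distributions. The first lemma packages the classical fact that the uniform norm of $\Delta v$ does not control that of $\partial_1\partial_2v$ (cf. [dLM]).

**Lemma 2.1.** *Let $\eta>0$. There are integers $k_n$ and a linear map $\theta\mapsto v_\theta$, from $c_0=(\bigoplus_n\ell_\infty^{k_n})_{c_0}$ into the continuous functions on $\mathbb R^2$, such that:*

(a) *$\|v_\theta\|_\infty\le\eta\|\theta\|$ and $\|\Delta v_\theta\|_\infty\le\eta\|\theta\|$.*

(b) *For every large $n$ and every $\bar t\in\mathbb R^2$, there is $\theta'$ supported in the $n$-th block with $\|\theta'\|\le\frac12$ and*
$$v_{\theta'}(\bar t+t)=4t_1t_2+O(|t|^3)\qquad(t\to0).$$

*Proof.* Put
$$g_m(t)=\frac4{L_m}\sum_{j,k=1}^m\frac{\sin jt_1\,\sin kt_2}{jk(j^2+k^2)},\qquad L_m=\sum_{j,k=1}^m\frac1{j^2+k^2}.$$
Then $g_m(t)=4t_1t_2+O(|t|^3)$ and
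$$\Delta g_m=-\frac4{L_m}\Big(\sum_{j\le m}\frac{\sin jt_1}j\Big)\Big(\sum_{k\le m}\frac{\sin kt_2}k\Big).$$
These sine sums are uniformly bounded, as is the double sum defining $g_m$. Since $L_m\to\infty$, we can choose $m_n$ so that $\varphi_n=(1-\Delta)g_{m_n}$ has uniform norm at most $4^{-n}$.

The translates of $\varphi_n$ span a finite-dimensional subspace of $C(\mathbb T^2)$. Every finite-dimensional subspace of a $C(K)$ space lies in a subspace that is $2$-isomorphic to some $\ell_\infty^k$ [LP]. Hence there is a contraction $J_n\colon\ell_\infty^{k_n}\to C(\mathbb T^2)$ under which each translate of $\varphi_n$ has a preimage of norm at most $2\cdot4^{-n}$. Define
$$v_\theta=\frac\eta2(1-\Delta)^{-1}\sum_{n\ge1}2^{-n}J_n\theta_n,$$
regarded as a periodic function on $\mathbb R^2$.

The operator $(1-\Delta)^{-1}$ is a contraction on $C(\mathbb T^2)$, and $\Delta(1-\Delta)^{-1}=(1-\Delta)^{-1}-1$. This gives (a). Each translate of $g_{m_n}$ equals $v_{\theta'}$ for some $\theta'$ in the $n$-th block with $\|\theta'\|\le4\eta^{-1}2^{-n}$. This gives (b). ∎

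We write $P^*(\zeta)=\sup_t(\zeta\cdot t-P(t))$ for the Legendre transform of a function $P$.

**Lemma 2.2.** *There is $\eta_0>0$ with the following property. Let $P\colon\mathbb R^2\to[0,\infty)$ be continuous, with $P(0)=0$ and $|\Delta P-2|\le\eta_0$. Suppose that $P(t)\ge|t|^2/4$ for $|t|\ge1$, with equality at some point of the unit circle. Then $P^*(e)+P^*(-e)\le3/4$ for some unit vector $e$.*

*Proof.* Suppose that $P_n$ are counterexamples with $|\Delta P_n-2|\le\eta_n\to0$. On the disc $|t|\le\rho$, let $h_n$ be the harmonic function with boundary values $P_n-|t|^2/2$. The maximum principle gives
$$\big|P_n-|t|^2/2-h_n\big|\le\eta_n\rho^2/4.$$
We have $h_n\ge-\rho^2/2$ and $h_n(0)\to0$. By Harnack's inequality and a diagonal argument, we may assume that $P_n$ converges locally uniformly to $P=|t|^2/2+h$, where $h$ is harmonic on $\mathbb R^2$.

Since $h(0)=0$ and $h\ge-|t|^2/2$, the mean of $|h|$ over the circle of radius $\rho$ is at most $\rho^2$. So $h$ is a polynomial of degree at most two. As $P\ge0=P(0)$, we get $P(t)=\frac12\langle Qt,t\rangle$ with $\operatorname{tr}Q=2$. The minimum of $P$ on the unit circle is $1/4$, so the eigenvalues of $Q$ are $1/2$ and $3/2$.

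Let $e$ be a unit eigenvector for $3/2$. The suprema defining $P_n^*(\pm e)$ may be restricted to $|t|\le4$. Hence $P_n^*(\pm e)\to P^*(\pm e)=1/3$, a contradiction. ∎

### The space and the operator

Let $N$ be the norm of $Y$, and let $y_0$ be a unit vector at which the hypothesis of Theorem B holds. The form $D^2N(y_0)$ is positive semidefinite and has $y_0$ in its kernel. So there is a linear map $B\colon\mathbb R^2\to\ker DN(y_0)$ with
$$D^2N(y_0)(B\xi,B\xi)=\tfrac78|\xi|^2.$$
Then $\|(1-|\xi|^2/2)y_0+B\xi\|=1-|\xi|^2/16+o(|\xi|^2)$. By symmetry and convexity in $a$, we can fix $r\in(0,1]$ such that
$$\|ay_0+B\xi\|<1\quad\text{if }\ |a|+\tfrac12|\xi|^2\le1,\ \ |\xi|\le r,\ \ (a,\xi)\ne(\pm1,0).\tag{2.1}$$

For $0<\eta\le\min(\eta_0,\frac12)$, take $v_\theta$ from Lemma 2.1. Let $X=X_\eta$ be $\mathbb R\times\mathbb R^2\times c_0$ with the norm
$$\|(a,\xi,\theta)\|=\max\left\{\sup_{t\in\mathbb R^2}\frac{|a+\xi\cdot t+v_\theta(t)|}{1+|t|^2/2},\ \frac{|\xi|}r,\ \|\theta\|\right\}.$$
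This space is isomorphic to $c_0$. Define the rank-three operator
$$T(a,\xi,\theta)=ay_0+B\xi.$$

To $x=(a,\xi,\theta)$ associate the function
$$P_x(t)=1+\tfrac12|t|^2-a-\xi\cdot t-v_\theta(t).$$
We use two facts about the unit ball.

(i) If $x\in B_X$, then $P_x\ge0$, $|\Delta P_x-2|\le\eta$, and $|a|+|\xi|^2/2\le1+\eta$. For the last inequality, take $t=\pm\xi$ in the definition of the norm.

(ii) If $a\ge0$, $|\xi|\le r$, $\|\theta\|\le1$ and $P_x\ge0$, then $x\in B_X$. Indeed, the remaining inequality holds because $1+|t|^2/2+a+\xi\cdot t+v_\theta(t)\ge1-r^2/2-\eta\ge0$.

We prove that, for small $\eta$, no operator $S$ with $\|S-T\|\le\eta$ attains its norm. Suppose that such an $S$ attains its norm for a sequence of values $\eta\to0$. Then
$$\mathcal M=\{x=(a,\xi,\theta)\in B_X: a\ge0,\ \|Sx\|=\|S\|\}$$
is nonempty. Below, $o(1)$ refers to $\eta\to0$ and is uniform in $x\in\mathcal M$.

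Since $\|S\|\ge\|S(1,0,0)\|\ge1-\eta$, it follows from (i), (2.1) and compactness that
$$(a,\xi)=(1,0)+o(1),\qquad Sx=y_0+o(1)\qquad(x\in\mathcal M).$$
For $x\in\mathcal M$ put $\Phi(\alpha,\zeta)=\|S(x+(\alpha,\zeta,0))\|-\|S\|$. The norm of $(\alpha,\zeta,0)$ does not depend on $\eta$, and $N$ is $C^2$ near $y_0$. Therefore, at points $(\alpha,\zeta)=o(1)$,
$$\partial_\alpha\Phi=1+o(1),\qquad D^2\Phi=\operatorname{diag}(0,\tfrac78,\tfrac78)+o(1).\tag{2.2}$$
In particular, $\min P_x=0$ for small $\eta$. Otherwise (ii) would allow us to increase $a$ slightly, and with it $\|Sx\|$.

**Claim.** *For small $\eta$, if $x\in\mathcal M$ and $P_x(\bar t)=0$, then $P_x(t)\ge\frac14|t-\bar t|^2$ for all $t$.*

*Proof.* The function $P_x$ differs by at most $\eta$ from $\frac12|t-\xi|^2$ plus a constant. Consequently every maximizer of $\zeta\cdot t-P_x(t)$ lies within $2\sqrt\eta$ of $\xi+\zeta$. In particular, $|\bar t-\xi|\le2\sqrt\eta$. Since $P_x(\xi)\ge0$, we also have $P_x(t)\ge\frac12|t-\xi|^2-2\eta$.

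Suppose the claim fails. Let $R$ be the largest value of $|t-\bar t|$ among the points where $P_x(t)\le\frac14|t-\bar t|^2$. Then $0<R=O(\sqrt\eta)$. Lemma 2.2 applies to $t\mapsto R^{-2}P_x(\bar t+Rt)$ and gives $\zeta$ with $|\zeta|=R$ and
$$0\le\sigma:=P_x^*(\zeta)+P_x^*(-\zeta)\le\tfrac34R^2.$$
Both $\bar t$ and the maximizers defining $P_x^*(\pm\zeta)$ are $o(1)$. As $P_x\ge0=P_x(\bar t)$, it follows that $P_x^*(\pm\zeta)=o(1)R$.

Put $z_\pm=(-P_x^*(\pm\zeta),\pm\zeta)$. By (ii), both points $x+(z_\pm,0)$ lie in $B_X$, so $\Phi(z_\pm)\le0$. The midpoint of $z_+$ and $z_-$ is $(-\sigma/2,0)$. Taylor's formula and (2.2) give
$$0\ge\Phi(z_+)+\Phi(z_-)=2\Phi(-\sigma/2,0)+\big(\tfrac78+o(1)\big)R^2\ge\big(\tfrac78-\tfrac34+o(1)\big)R^2.$$
This is a contradiction. ∎

Now fix a small $\eta$, a point $x=(a,\xi,\theta)\in\mathcal M$ and a zero $\bar t$ of $P_x$. As in Lindenstrauss's examples [L], we use the room left in the tail of $\theta$. Choose a large $n$ with $\|\theta_n\|\le\frac12$. Take $\theta'$ from Lemma 2.1(b), and put $g=v_{\theta'}$. Note that $|g(t)|\le C|t-\bar t|^2$ for some $C$ and all $t$.

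Let $s$ be the largest number in $[0,1]$ with $s|g|\le P_x$. By (ii), the points $x_\pm=(a,\xi,\theta\pm s\theta')$ lie in $B_X$. Their midpoint is in $\mathcal M$, so both are in $\mathcal M$. The functions $P_{x_\pm}=P_x\mp sg$ vanish at $\bar t$, and the Claim gives
$$P_x(t)-s|g(t)|\ge\tfrac14|t-\bar t|^2\ge\frac{|g(t)|}{4C}.$$
By maximality, $s=1$. Thus $|g|\le P_x$.

The mean of $|g|$ over the circle of radius $\rho$ about $\bar t$ is $\frac4\pi\rho^2+O(\rho^3)$. The mean of $P_x$ over that circle is at most $\frac{2+\eta}4\rho^2$, because $\Delta P_x\le2+\eta$ and $P_x(\bar t)=0$. For small $\rho$ this contradicts $|g|\le P_x$. Theorem B is proved. ∎

## 3. A Bishop–Phelps theorem along a semigroup

Let $(S_s)_{s\ge0}$ be a strongly continuous semigroup of contractions on a Banach space $Z$. Fix $F\in Z^*$ and $b,c>0$.

A *control* is an element of the ball $\mathcal U$ of radius $c$ in $L_1([0,b];Z)^*$. We give $\mathcal U$ the weak\* topology, in which it is compact. For an interval $I$ and an integrable function $z\colon I\to Z$, we write
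$$\int_I\langle e,z(s)\rangle\,ds:=e(1_Iz).$$
This is only notation; we do not need to represent $e$ by a function. For $0\le\tau\le b$, define $H_e(\tau)\in Z^*$ by
$$\langle H_e(\tau),z\rangle=\langle F,S_\tau z\rangle+\int_0^\tau\langle e,S_{\tau-s}z\rangle\,ds.$$
The path $H_e$ is bounded and weak\* continuous. For $a\le\tau$ it satisfies
$$\langle H_e(\tau),z\rangle=\langle H_e(a),S_{\tau-a}z\rangle+\int_a^\tau\langle e,S_{\tau-s}z\rangle\,ds.\tag{3.1}$$

**Proposition 3.1.** *Let $E>0$ and suppose that $\|S_b^*F\|>\|F\|-Eb$. Then there are $e\in\mathcal U$ and $\tau_*\in[0,b]$ such that $H_e(\tau_*)$ attains its norm and*
$$\|H_e(\tau)\|\le\|H_e(\tau_*)\|+(E+c)(\tau_*-\tau)\qquad(0\le\tau\le\tau_*).\tag{3.2}$$

The idea is to keep $\|H_e\|$ below a moving ceiling for as long as possible. When this is no longer possible, separation produces almost norming vectors, and these define the next ceiling. The ceiling's rate of descent drops in proportion to the distance the vectors have moved. That forces the vectors to converge.

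*Proof.* We construct the following objects for $n\ge0$:

- nested intervals $[a_n,b_n]$ with $a_n<b_n$, and numbers $w_n$;
- decreasing sets $\mathcal U_n$, each consisting of all controls with one prescribed restriction to $L_1([0,a_n];Z)$;
- piecewise continuous maps $z_n\colon[a_n,b_n)\to B_Z$ with relatively compact range.

Given these, put
$$E_n(s)=E-c\sum_{j=1}^n\|z_j(s)-z_{j-1}(s)\|$$
and define the ceiling
$$W_n(e,\tau)=w_n+\int_{a_n}^\tau\big(\langle e,z_n(s)\rangle-E_n(s)\big)\,ds.$$
The function $\tau\mapsto W_n(e,\tau)+(E+c)\tau$ is nondecreasing. We require:

$(*_n)$ Every $e\in\mathcal U_n$ satisfies $\|H_e(a_n)\|\le w_n$, and $\|H_e(\tau)\|>W_n(e,\tau)$ for some $\tau\in(a_n,b_n]$.

**Initial step.** Choose $z\in B_Z$ with $\langle F,S_bz\rangle>\|F\|-Eb$. Set $[a_0,b_0]=[0,b]$, $w_0=\|F\|$, $\mathcal U_0=\mathcal U$ and $z_0(s)=S_{b-s}z$. Then $\langle H_e(b),z\rangle>W_0(e,b)$ for every $e$, so $(*_0)$ holds.

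**Inductive step.** Let $a$ be the supremum of those $a'\in[a_n,b_n]$ for which some $e\in\mathcal U_n$ satisfies
$$\|H_e(\tau)\|\le W_n(e,\tau)\qquad(a_n\le\tau\le a').\tag{3.3}$$
The sets of controls satisfying (3.3) are compact and decrease with $a'$. By compactness and the weak\* continuity of $H_e$, some control satisfies (3.3) with $a'=a$. By $(*_n)$, we have $a<b_n$.

Put $a_{n+1}=a$, and let $\mathcal U_{n+1}$ consist of the controls that agree with this one on $[0,a]$. Both $H:=H_e(a)$ and $w_{n+1}:=W_n(e,a)$ are independent of $e\in\mathcal U_{n+1}$, and $\|H\|\le w_{n+1}$.

Let $b'=\min(b_n,a+2^{-n-1})$. By maximality of $a$, for every $e\in\mathcal U_{n+1}$ there are $\tau\in(a,b']$ and $\zeta\in B_Z$ with $\langle H_e(\tau),\zeta\rangle>W_n(e,\tau)$. By compactness, finitely many pairs $(\tau_i,\zeta_i)$ suffice. Thus the continuous affine functions
$$\lambda_i(e)=\langle H_e(\tau_i),\zeta_i\rangle-W_n(e,\tau_i)$$
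satisfy $\max_i\lambda_i>0$ on $\mathcal U_{n+1}$, and each $\lambda_i$ is positive somewhere on $\mathcal U_{n+1}$.

Separate the compact convex set $\{(\lambda_i(e))_i:e\in\mathcal U_{n+1}\}$ from the closed negative orthant. We get convex weights $p_i$ such that $\sum_ip_i\lambda_i>0$ on $\mathcal U_{n+1}$. Discard the indices with $p_i=0$. Put $b_{n+1}=\max_i\tau_i$ and, for $a\le s<b_{n+1}$,
$$m(s)=\sum_{i:\,\tau_i>s}p_i,\qquad z_{n+1}(s)=\frac1{m(s)}\sum_{i:\,\tau_i>s}p_iS_{\tau_i-s}\zeta_i.$$
With $\kappa=\sum_ip_i\langle H,S_{\tau_i-a}\zeta_i\rangle-w_{n+1}$, formula (3.1) gives
$$\sum_ip_i\lambda_i(e)=\kappa+\int_a^{b_{n+1}}\big\langle e,m(s)(z_{n+1}(s)-z_n(s))\big\rangle\,ds+\int_a^{b_{n+1}}mE_n\,ds.$$
The restriction of $e\in\mathcal U_{n+1}$ to $L_1([a,b];Z)$ is an arbitrary functional of norm at most $c$. Minimizing over $e$ therefore yields
$$\kappa+\int_a^{b_{n+1}}mE_{n+1}\,ds>0.$$
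By (3.1) again, for every $e\in\mathcal U_{n+1}$ the left side equals
$$\sum_ip_i\big(\langle H_e(\tau_i),\zeta_i\rangle-W_{n+1}(e,\tau_i)\big).$$
This proves $(*_{n+1})$.

We also record that $z_{n+1}$ is almost norming. Since $\lambda_i$ is positive for some control, (3.1) gives
$$\langle H,S_{\tau_i-a}\zeta_i\rangle\ge w_{n+1}-(E+2c)2^{-n-1}.$$
Apply (3.1) once more, on $[a,s]$, and take the convex combination defining $z_{n+1}(s)$. Writing $j=n+1$, we get
$$\langle H_e(s),z_j(s)\rangle\ge w_j-(E+3c)2^{-j}\qquad(e\in\mathcal U_j,\ a_j\le s<b_j).\tag{3.4}$$

**Passage to the limit.** Choose $e\in\bigcap_n\mathcal U_n$, and let $\tau_*=\lim a_n=\lim b_n$.

Consider the control $e'\in\mathcal U_n$ that vanishes after time $a_n$. It satisfies $\|H_{e'}(\tau)\|\le w_n$ and $W_n(e',\tau)=w_n-\int_{a_n}^\tau E_n$ on $[a_n,b_n]$. By $(*_n)$, there is $s_n\in[a_n,b_n)$ with $E_n(s_n)>0$. That is,
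$$\sum_{j=1}^n\|z_j(s_n)-z_{j-1}(s_n)\|<E/c.$$
Along a diagonal subsequence, $z_j(s_n)$ converges in norm to some $y_j\in B_Z$ for every $j$. Then $\sum_j\|y_j-y_{j-1}\|\le E/c$, so $y_j$ converges to some $y\in B_Z$.

By (3.4), $\langle H_e(\tau_*),y_j\rangle\ge w_j-(E+3c)2^{-j}$. Hence
$$\limsup_jw_j\le\langle H_e(\tau_*),y\rangle\le\|H_e(\tau_*)\|\le\liminf_j\|H_e(a_j)\|\le\liminf_jw_j.$$
So $H_e(\tau_*)$ attains its norm at $y$, and $w_j\to\|H_e(\tau_*)\|$.

Finally, if $a_n\le\tau\le a_{n+1}$ and $j>n$, then
$$\|H_e(\tau)\|\le W_n(e,\tau)\le w_j+(E+c)(a_j-\tau).$$
Letting $j\to\infty$ gives (3.2). ∎

## 4. A second-order Bishop–Phelps theorem

**Proposition 4.1.** *Let $f\in X^*$ have norm one, and let $G\colon\mathbb R^d\to X^*$ be linear. Suppose that, for a positive semidefinite matrix $Q$,*
$$\|f+Gt\|\le1+\tfrac12\langle Qt,t\rangle+o(|t|^2)\qquad(t\to0).$$
*Let $M$ be positive definite with $\operatorname{tr}(M^{-1}Q)<1$. Then there are $r>0$, norm-attaining functionals $f_n\to f$ of norm one, and linear maps $G_n\to G$, such that for all $n$*
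$$\|f_n+G_nt\|\le1+\tfrac12\langle Mt,t\rangle\qquad(|t|\le r).$$

Let $p_s(t)=(4\pi s)^{-d/2}e^{-|t|^2/4s}$ be the heat kernel, and set $p_s=0$ for $s\le0$.

For $y\in\mathbb R^d\setminus\{0\}$, choose an orthogonal basis $y,y_2,\dots,y_d$ of vectors of length $|y|$. Let $\xi_y=y+\sum_{j\ge2}\varepsilon_jy_j$, with independent uniform random signs $\varepsilon_j$. Then
$$\mathbb E\,\xi_y=y,\qquad\mathbb E\,\xi_y\xi_y^{T}=|y|^2I,\qquad|\xi_y|=\sqrt d\,|y|.\tag{4.1}$$
When $d=1$, this is just $\xi_y=y$.

A solution of the heat equation with bounded forcing need not have bounded second derivatives. The next lemma shows that its tangent plane is nevertheless quadratically close to an average of its values at an *earlier time*. This is why we need (3.2).

**Lemma 4.2.** *There is a constant $C_d$ such that, for all $y\ne0$,*
$$\int_0^\infty\!\!\int_{\mathbb R^d}\Big|\mathbb E\,p_{s-|y|^2/2}(t+\xi_y)-p_s(t)-y\cdot\nabla p_s(t)\Big|\,dt\,ds\le C_d|y|^2.$$

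*Proof.* By parabolic scaling we may assume $|y|=1$. Spatial derivatives of $p_s$ of order $k$ have $L_1$ norm $O(s^{-k/2})$. For $s\le1$ the inner integral is therefore at most $2+O(s^{-1/2})$.

For $s>1$, consider the $L_1(\mathbb R^d)$-valued function
$$\varphi(\lambda)=\mathbb E\,p_{s-\lambda^2/2}(\cdot+\lambda\xi_y),\qquad0\le\lambda\le1.$$
By (4.1), $\varphi'(0)=y\cdot\nabla p_s$ and $\varphi''(0)=\Delta p_s-\partial_sp_s=0$. After replacing $\partial_s$ by $\Delta$, the derivative $\varphi'''$ involves only spatial derivatives of order at least three, at times at least $s/2$. So the inner integral, which is $\|\varphi(1)-\varphi(0)-\varphi'(0)\|_1$, is $O(s^{-3/2})$. Both bounds are integrable on their ranges. ∎

*Proof of Proposition 4.1.* After a linear change of variable, we may assume that $M=I$ and $\operatorname{tr}Q<1$. After enlarging $Q$ slightly, we may also assume that $Q$ is positive definite and that $\|f+Gt\|\le1+\frac12\langle Qt,t\rangle$ near $0$. Fix $E>\operatorname{tr}Q$ and $c>0$ with
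$$E+c+2C_dc<1.\tag{4.2}$$

Let $\chi\colon\mathbb R^d\to[0,1]$ be smooth, equal to $1$ near $0$, and supported in a sufficiently small ball. Put
$$F(t)=\chi(t)\big(1-\tfrac12\langle Qt,t\rangle\big)(f+Gt).$$
Then $\|F(t)\|<1$ for $t\ne0$, and
$$F(0)=f,\qquad DF(0)=G,\qquad\Delta F(0)=-(\operatorname{tr}Q)f.$$
Choose $\rho>0$ such that $\|\Delta F(t)\|\le E$ for $|t|\le\rho$. Define
$$U(\tau,\cdot)=p_\tau*F\quad(\tau>0),\qquad U(\tau,\cdot)=F+\tau\Delta F\quad(\tau\le0).$$

Let $Z=L_1(\mathbb R^d;X)$, and let $(S_s)$ be the heat semigroup on $Z$. Regard $F$ as a norm-one element of $Z^*$. For all small $b>0$,
$$\|S_b^*F\|\ge\|U(b,0)\|=1-b\operatorname{tr}Q+O(b^2)>1-Eb.$$
Take $e$ and $\tau_*$ from Proposition 3.1, and put $\nu=\|H_e(\tau_*)\|$. In what follows, implied constants do not depend on $b$.

**A norm-attaining functional on $X$.** Identify $L_1([0,b];Z)$ with $L_1([0,b]\times\mathbb R^d;X)$. For $\tau\le b$, define $V(\tau,t)\in X^*$ by
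$$V(\tau,t)(x)=e\big((s,t')\mapsto p_{\tau-s}(t-t')\,x\big).$$
This is norm continuous in $t$, has norm at most $cb$, and vanishes for $\tau\le0$.

Put $h=U+V$. For $0\le\tau\le b$ we have
$$\langle H_e(\tau),z\rangle=\int_{\mathbb R^d}h(\tau,t)(z(t))\,dt\qquad(z\in Z).$$
For $z=\varphi\otimes x$ this follows by interchanging $e$ with a Bochner integral, and the general case follows by density. In particular, $\|H_e(\tau)\|=\sup_t\|h(\tau,t)\|$.

Since $\sup_t\|h(\tau_*,t)-F(t)\|=O(b)$, we have $\nu\to1$ as $b\to0$. Let $z$ be a unit vector with $\langle H_e(\tau_*),z\rangle=\nu$. Then $h(\tau_*,t)(z(t))=\nu\|z(t)\|$ almost everywhere. So there is a point $t_*$ such that
$$f_b:=h(\tau_*,t_*)$$
has norm $\nu$ and attains its norm. As $b\to0$ we have $\|F(t_*)\|\to1$. Hence $t_*\to0$ and $f_b\to f$.

Define a linear map $G_b\colon\mathbb R^d\to X^*$ by
$$(G_by)(x)=\big(D_tU(\tau_*,t_*)y\big)(x)+e\big((s,t')\mapsto(y\cdot\nabla p_{\tau_*-s})(t_*-t')\,x\big).$$
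The second term is $O(\sqrt b\,|y|\,\|x\|)$, so $G_b\to G$.

**The second-order bound.** First, we have
$$\|h(\tau,t)\|\le\nu+(E+c)(\tau_*-\tau)\qquad(\tau\le\tau_*,\ |t|\le\rho).\tag{4.3}$$
For $\tau\ge0$ this is (3.2). For $\tau<0$, combine $\|h(\tau,t)\|\le1+E|\tau|$ with $1\le\nu+(E+c)\tau_*$, which is (3.2) at time $0$.

Next, $\partial_\tau U$ is Lipschitz in $(\tau,t)$. For $\tau\ge0$ it equals $\Delta U$, and the third spatial derivatives of $U$ are uniformly bounded there. Taylor's formula and (4.1) give, for $0<|y|\le1$,
$$\mathbb E\,U(\tau_*-\tfrac12|y|^2,\,t_*+\xi_y)=U(\tau_*,t_*)+D_tU(\tau_*,t_*)y+O(|y|^3).$$
Applying Lemma 4.2 to the kernel defining $V$, we obtain
$$\big\|\mathbb E\,h(\tau_*-\tfrac12|y|^2,\,t_*+\xi_y)-f_b-G_by\big\|\le C_dc|y|^2+O(|y|^3).$$
If $|t_*|\le\rho/2$ and $\sqrt d\,|y|\le\rho/2$, then (4.3) yields
$$\|f_b+G_by\|\le\nu+\tfrac12(E+c+2C_dc)|y|^2+O(|y|^3).$$
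By (4.2), there is $r>0$ such that the right side is at most $\nu(1+|y|^2/2)$ for all $|y|\le r$ and all small $b$. The pairs $(f_b/\nu,G_b/\nu)$, along a sequence $b\to0$, have the required properties. ∎

## 5. Proofs of Theorems A and C

### Proof of Theorem A

The one-dimensional case is the Bishop–Phelps theorem, so let $\dim Y=d+1\ge2$. Every linear map $Y^*\to X^*$ is the adjoint of an operator $X\to Y$, and we work with adjoints. Let $R_0\colon Y^*\to X^*$ be the norm-one map to be approximated.

**Step 1: a single norming direction.** The convex function $B\mapsto\|R_0B\|$ on $\mathcal L(Y^*)$ is differentiable almost everywhere. After composing $R_0$ with an invertible map close to the identity and normalizing, we may assume that this function is differentiable at the identity.

Suppose $\|R_0v\|=\|v\|=1$, and choose $x^{**}\in B_{X^{**}}$ with $x^{**}(R_0v)=1$. Then $B\mapsto x^{**}(R_0Bv)$ is a subgradient at the identity, so it is the derivative. This nonzero elementary tensor determines the line through $v$. Hence $R_0$ attains its norm only at two unit vectors $\pm v_0$.

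Complete $v_0$ to a basis $v_0,\dots,v_d$ of $Y^*$, and write $v(t)=v_0+\sum_{j\ge1}t_jv_j$. Scale $v_1,\dots,v_d$ so that $t\mapsto v(t)$ is $\frac18$-Lipschitz. The convex functions
$$u(t)=\|R_0v(t)\|,\qquad w(t)=\|v(t)\|$$
are $\frac18$-Lipschitz, $u(0)=w(0)=1$, and $u<w$ away from $0$. By compactness, there is an open neighbourhood $\mathcal N$ of $R_0$ such that
$$\|Rv\|<\|v\|\quad\text{if }R\in\mathcal N\text{ and }v\text{ is not a multiple of any }v(t)\text{ with }|t|<1.\tag{5.1}$$

**Step 2: the hypothesis in coordinates.** Use the dual coordinates $(a,\zeta)\in\mathbb R\times\mathbb R^d$ on $Y$. Put
$$\psi(\zeta)=-\max\{a:(a,\zeta)\in B_Y\},$$
with value $+\infty$ if there is no such $a$. Then $\psi$ is closed and convex, and $w=\psi^*$. Hence $\psi=w^*$.

We claim that $\psi$ has a Hessian of rank at most one at almost every point of its domain. The boundary of the domain is null. For interior $\zeta$, put $\gamma(\zeta)=(-\psi(\zeta),\zeta)$. The map $(\rho,\zeta)\mapsto\rho\gamma(\zeta)$, $\rho>0$, has a locally Lipschitz inverse. By homogeneity, the norm $N$ of $Y$ therefore has a Hessian of rank at most one at $\gamma(\zeta)$ for almost every $\zeta$.

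If $\psi$ also has a Hessian at $\zeta$, expanding $N\circ\gamma=1$ to second order gives
$$\partial_aN\cdot D^2\psi=(D\gamma)^T\,D^2N\,D\gamma.$$
Here $\partial_aN>0$, since the points just below $\gamma(\zeta)$ are interior to $B_Y$. This proves the claim.

**Step 3: a good contact point.** We use inf-convolution and the argument of Jensen's lemma, as in the theory of viscosity solutions [CIL, Appendix]. For small $\eta>0$, let
$$w_\eta(t)=\min_s\Big(w(s)+\frac{|s-t|^2}{2\eta}\Big)$$
be the Moreau envelope of $w$. It is convex and $C^1$, the function $w_\eta-|t|^2/2\eta$ is concave, and $w_\eta\to w$ uniformly. The minimum is attained at $s=t-\eta\nabla w_\eta(t)$, and $\nabla w_\eta(t)\in\partial w(s)$.

Put $\phi=w_\eta-u-\eta|t|^2$. Let $\Gamma$ be the compact set of points that minimize $\phi(t)-p\cdot t$ over $|t|\le2$ for some $|p|\le\eta$. Since $w-u$ has its unique minimum at $0$, the set $\Gamma$ shrinks to $0$ as $\eta\to0$. We may assume $\Gamma\subset\{|t|\le\frac14\}$.

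The function $\phi-|t|^2/2\eta$ is concave. So at a point $t\in\Gamma$ with associated vector $p$, the function $\phi$ is differentiable with gradient $p$, and
$$0\le\phi(t+h)-\phi(t)-p\cdot h\le|h|^2/2\eta\qquad(|t+h|\le2).\tag{5.2}$$
For two such pairs $(t,p)$ and $(t',p')$, and $|h|\le1$, it follows that
$$(p'-p)\cdot h\le(|h|^2+|t-t'|^2)/2\eta.$$
Taking $|h|=|t-t'|$ shows that $\nabla\phi$ is Lipschitz on $\Gamma$. It maps $\Gamma$ onto the ball $|p|\le\eta$, so $\Gamma$ has positive measure.

On $\Gamma$ the function $u$ is also differentiable, and $\nabla w_\eta=\nabla\phi+\nabla u+2\eta t$. Both $\nabla\phi$ and $\nabla u$ are monotone on $\Gamma$. Hence
$$|\nabla w_\eta(t)-\nabla w_\eta(t')|\ge2\eta|t-t'|\qquad(t,t'\in\Gamma),$$
so preimages of null sets under $\nabla w_\eta|_\Gamma$ are null. Note that $\nabla w_\eta$ takes values in the domain of $\psi$. We can therefore choose $t_0\in\Gamma$ such that:

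- $u$ has a Hessian $Q$ at $t_0$;
- $\psi$ has a Hessian $A$ of rank at most one at $\zeta=\nabla w_\eta(t_0)$.

Put $s_0=t_0-\eta\zeta$; for small $\eta$ we have $|s_0|\le\frac12$. Define
$$\ell(h)=w(s_0)+\zeta\cdot h,\qquad\lambda(h)=u(t_0)+\nabla u(t_0)\cdot h,\qquad\omega(h)=w(s_0+h)-\ell(h).$$
The definition of $w_\eta$ gives $w(s_0+h)-w(s_0)\ge w_\eta(t_0+h)-w_\eta(t_0)$. Together with (5.2), this yields
$$\omega(h)\ge u(t_0+h)-\lambda(h)+\eta|h|^2\qquad(|h|\le\tfrac32).\tag{5.3}$$
On this ball $\ell,\lambda\ge\frac34$. Moreover $\ell-\lambda\to0$ uniformly on it as $\eta\to0$, because $s_0,t_0\to0$ and $\zeta-\nabla u(t_0)=\nabla\phi(t_0)+2\eta t_0$.

**Step 4: the trace condition.** By (5.3), $\omega(h)\ge\frac12\langle(Q+\eta I)h,h\rangle$ on a small ball about $0$. By convexity, $\omega$ is at least a positive multiple of $|h|$ outside that ball. Hence, for small $k$,
$$\omega^*(k)\le\tfrac12\langle(Q+\eta I)^{-1}k,k\rangle.$$
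On the other hand, since $\zeta\in\partial w(s_0)$,
$$\omega^*(k)=\psi(\zeta+k)-\psi(\zeta)-s_0\cdot k=\tfrac12\langle Ak,k\rangle+o(|k|^2).$$
Thus $(Q+\eta I)^{1/2}A(Q+\eta I)^{1/2}\le I$. This matrix has rank at most one, so its trace is at most one. (This is the only use of the rank hypothesis.) Therefore $\operatorname{tr}(AQ)+\eta\operatorname{tr}A\le1$, which implies $\operatorname{tr}(AQ)<1$.

For a small $\delta>0$, the matrix $M=(A+\delta I)^{-1}$ satisfies $\operatorname{tr}(M^{-1}Q)<1$. Taking $k=Mh$ in $\omega(h)\ge k\cdot h-\omega^*(k)$ gives
$$\omega(h)\ge\tfrac12\langle Mh,h\rangle\qquad\text{for small }h.\tag{5.4}$$

**Step 5: the approximating operators.** Put
$$f=\frac{R_0v(t_0)}{u(t_0)},\qquad Gh=R_0v(t_0+h)-\lambda(h)f.$$
Then $\|f\|=1$, and $G$ is linear with $\|G\|\le\frac14$. For $0<\varepsilon<1$, define a linear map $R\colon Y^*\to X^*$ by
$$Rv(s_0+h)=\ell(h)f+(1-\varepsilon)Gh\qquad(h\in\mathbb R^d).$$
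Since $Rv(s_0+h)-R_0v(t_0+h)=(\ell-\lambda)(h)f-\varepsilon Gh$, we have $R\to R_0$ as $\varepsilon,\eta\to0$.

Fix $\varepsilon$, and then $\eta$, so small that $R$ is as close to $R_0$ as desired, $R\in\mathcal N$, and $(1-\varepsilon)\lambda\le\ell$ on $|h|\le\frac32$. We can write
$$Rv(s_0+h)=(1-\varepsilon)R_0v(t_0+h)+\big(\ell(h)-(1-\varepsilon)\lambda(h)\big)f.$$
Using $u(t_0+h)\ge\lambda(h)$ and (5.3), we get, for $|h|\le\frac32$,
$$\|Rv(s_0+h)\|\le\ell(h)+(1-\varepsilon)\big(u(t_0+h)-\lambda(h)\big)\le w(s_0+h)-\eta|h|^2.\tag{5.5}$$

We have $\|\lambda(h)f+Gh\|=\lambda(h)+\frac12\langle Qh,h\rangle+o(|h|^2)$. The substitution $t=h/\lambda(h)$ turns this into
$$\|f+Gt\|=1+\tfrac12\lambda(0)\langle Qt,t\rangle+o(|t|^2).$$
Apply Proposition 4.1 with the matrices $\lambda(0)Q$ and $\lambda(0)M$ to obtain $f_n$ and $G_n$, $n\ge1$. Define $R_n$ by
$$R_nv(s_0+h)=\ell(h)f_n+(1-\varepsilon)G_nh.$$
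Then $R_n\to R$. Since $(1-\varepsilon)^2\lambda(0)<\ell(0)$, there is $r'>0$, independent of $n$, such that for $0<|h|\le r'$
$$\|R_nv(s_0+h)\|\le\ell(h)+\frac{(1-\varepsilon)^2\lambda(0)}{2\ell(h)}\langle Mh,h\rangle<\ell(h)+\tfrac12\langle Mh,h\rangle\le w(s_0+h).$$
The last inequality is (5.4). For $r'\le|h|\le\frac32$ and large $n$, the strict inequality $\|R_nv(s_0+h)\|<w(s_0+h)$ follows from (5.5). The remaining directions are covered by (5.1).

Consequently, for large $n$, we have $\|R_nv\|<\|v\|$ unless $v$ is a multiple of the unit vector $\bar v=v(s_0)/w(s_0)$, while $R_n\bar v=f_n$. Let $T_n\colon X\to Y$ be the operator with adjoint $R_n$. It has norm one, and attains its norm at any unit vector $x_n$ with $f_n(x_n)=1$.

It remains to see that $T_n$ is RSE. Let $y\in\overline{T_n(B_X)}$ have norm one, and write $y=T_n^{**}x^{**}$ with $x^{**}\in B_{X^{**}}$. A unit functional $v$ norming $y$ satisfies $\|R_nv\|=1$, so $v=\pm\bar v$. After a change of sign, $x^{**}(f_n)=1$.

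The bound $\|f_n+G_nt\|\le1+O(|t|^2)$ now forces $x^{**}\circ G_n=0$. This determines $x^{**}\circ R_n=y$. The same argument applies to $x_n$, so the only unit vectors in the compact set $\overline{T_n(B_X)}$ are $\pm T_nx_n$. Hence $T_n$ is RSE. ∎

### Proof of Theorem C

The case $n=1$ follows from the Hahn–Banach theorem, so let $n=d+1\ge2$. In an $n$-dimensional subspace of $X^*$, choose a unit vector $f$ at which the restricted norm has a Hessian. Let $G$ be an isomorphism of $\mathbb R^d$ onto the kernel of the derivative of that norm at $f$.

Apply Proposition 4.1 with $M$ a large multiple of $I$. We obtain a norm-attaining $f'$ of norm one and a linear map $G'$ such that $(a,t)\mapsto af'+G't$ is injective and $\|f'+G't\|\le1+O(|t|^2)$ near $0$. Using the triangle inequality away from $0$, we find $K$ with
$$\|f'+G't\|^2\le1+K^2|t|^2\qquad(t\in\mathbb R^d).$$
Thus $(a,t)\mapsto af'+K^{-1}G't$ is an injective contraction $\ell_2^n\to X^*$. It is the adjoint of a surjection $T\colon X\to\ell_2^n$ of norm one, and $|Tx|=1$ at any unit vector $x$ with $f'(x)=1$.

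As in [KLMW], take an injective operator $J\colon\ell_2^n\to Y$ and precompose it with a rotation so that it attains its norm at $Tx$. Then $JT$ has rank $n$ and attains its norm. ∎

**Remark 5.1.** *The norms on $\mathbb R^n$ with property B form a residual set in the topology of locally uniform convergence.*

This follows from Theorem A by an argument in the spirit of Zamfirescu [Z]. Let $\mathcal F_k$ be the set of norms $N$ for which there are Euclidean unit vectors $y,h$ with
$$t^2/k\le N(y+th)+N(y-th)-2N(y)\le kt^2\qquad(0\le t\le1/k).$$
This set is closed. It contains no polyhedral norm, so it is nowhere dense. A norm outside $\bigcup_k\mathcal F_k$ has zero Hessian wherever its Hessian exists, so Theorem A applies to it.

## 6. Proof of Theorem D

We combine Uhl's observation on norm attainment in $L_1$ [U] with the boundary uniqueness theorem for $H^\infty$. The predual of $H^\infty$ also underlies Lomonosov's counterexample to the complex Bishop–Phelps theorem for convex sets [Lo].

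We use three classical facts (see [Ga, Chapters II and IV]):

- the dual of $X=L_1/H_0^1$ is $H^\infty$, under the pairing $\int g\varphi$;
- every coset $[\varphi]\in X$ has a representative of minimal norm;
- a function in $H^\infty$ that vanishes on a subset of $\mathbb T$ of positive measure is zero.

We may assume $\|T\|=1$. Choose $\varphi\in L_1$ with $\|\varphi\|_1=1$ such that $y=T[\varphi]$ has norm one. Choose a norm-one $y^*$ with $y^*(y)=1$. Under either hypothesis, $y$ is the only point of $T(B_X)$ at which $\operatorname{Re}y^*$ equals $1$.

For a measurable set $A\subset\mathbb T$ we have $\operatorname{Re}y^*(T[\varphi1_A])\le\|\varphi1_A\|_1$, and likewise for its complement. The sum of these two inequalities is an equality, so each is an equality. Therefore
$$T[\varphi1_A]=\|\varphi1_A\|_1\,y.$$

Now let $z^*\in Y^*$ vanish at $y$, and put $g=T^*z^*\in H^\infty$. Then $\int_Ag\varphi=0$ for every $A$. So $g$ vanishes almost everywhere on $\{\varphi\ne0\}$, and hence $g=0$. It follows that $T(X)\subset\mathbb Cy$.

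The last assertion of the theorem holds because the operators of rank at most one form a proper closed subset of $\mathcal L(X,\ell_2^2)$. ∎
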